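\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbT}{\mathbb{T}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{Cantor spectrum of magnetic Laplacians on periodic graphs}
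\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Sunada's discrete magnetic Laplacian on an arbitrary connected graph with a free cocompact action of $\bbZ^2$. Our main result is that its spectrum is a Cantor set for almost every weakly invariant weight function and almost every periodic potential. Nothing is assumed about the number of vertex orbits, planarity, or the Lyapunov exponents. For a prescribed uniform field and potential we give a finite test, carried out at zero field, which guarantees nowhere dense spectrum at almost every flux. The kagome lattice passes this test. The proof sets the smoothness of the spectral density function in the flux against a norm estimate in cyclotomic fields.
\end{abstract}
\maketitle

\section*{Introduction}

Let $X$ be a connected graph on which a discrete group acts freely with finite quotient. A weight function $\sigma$ assigns a complex number of modulus one to each oriented edge, with $\sigma(\overline e)=\sigma(e)^{-1}$. It is \emph{weakly invariant} if all its translates are gauge equivalent to it. The associated discrete magnetic Laplacian (DML) of Sunada \cite{Sun} is
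\[
(\Delta_\sigma f)(v)=\deg(v)f(v)-\sum_{\mathfrak o(e)=v}\sigma(e)f(\mathfrak t(e)),
\]
where $\mathfrak o(e)$ and $\mathfrak t(e)$ are the initial and final vertices of $e$. For amenable groups, Mathai and Yates \cite{MY} approximated the spectral density function of $\Delta_\sigma$ by finite subgraphs, and their approximation conjecture was proved in \cite{MSY}. One application in \cite{MY} is a criterion for an interval to be a spectral gap. Whether a general DML has any gaps is singled out there as a central open question.

We address this question for the group $\bbZ^2$, which is the setting of the integer quantum Hall effect. On the square lattice it is the Ten Martini problem. That problem was solved by Avila and Jitomirskaya \cite{AJ}, following \cite{BS,CEY} and other work, and all labelled gaps are now known to be open \cite{AYZ,BF}. Cantor spectrum has also been proved for graphene \cite{BHJ}, and the Lieb lattice has been reduced to the almost Mathieu operator \cite{GSY}. For scalar Schr\"odinger operators with an analytic one-frequency potential, Goldstein and Schlag \cite{GS} proved Cantor spectrum at positive Lyapunov exponent for almost every frequency. Ge, Jitomirskaya and You have recently obtained every irrational frequency, both at positive exponent \cite{GJY2} and for their Type~I class \cite{GJY1}.

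Each of these results concerns an operator that reduces to a scalar three-term recurrence. A general periodic graph gives a matrix recurrence of high order with a singular leading coefficient, and several channels may conduct at the same energy. We know of no earlier result on Cantor spectrum in that generality.

The gauge classes of weakly invariant weight functions form a compact abelian group, and periodic real potentials form a finite dimensional vector space. ``Almost every'' refers to Haar and Lebesgue measure. Graphs have no loops or multiple edges.

\begin{theorem}[Cantor spectrum on every periodic graph]\label{t:main}
Let $X$ be a connected graph on which $\bbZ^2$ acts freely with finite quotient. For almost every weakly invariant weight function $\sigma$ and almost every $\bbZ^2$-periodic real potential $V$, the spectrum of $\Delta_\sigma+V$ is a Cantor set.
\end{theorem}

The period lattice is fixed, so only finitely many parameters are varied. Some parameters must be excluded, even at irrational flux: in Section~\ref{s:cons} we give a connected graph whose DML has an interval in its spectrum at every flux.

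Our second theorem concerns operators in which only the flux varies. Choose an equivariant map $\mathbf x$ from the vertices to $\bbQ^2$, and a periodic weight function $\chi_0$ whose values are roots of unity. The uniform field of flux $\theta$ over this background is
\begin{equation}\label{e:uniform}
\sigma_\theta(e)=\chi_0(e)\exp\bigl(i\pi\theta\,\mathbf x(\mathfrak o(e))\wedge\mathbf x(\mathfrak t(e))\bigr),
\qquad m\wedge n=m_1n_2-m_2n_1 .
\end{equation}
Let $\cP$ be the convex hull in $\bbR^2$ of the classes in $\bbZ^2$ of all vertex-disjoint families of oriented cycles in $X/\bbZ^2$.

\begin{theorem}[Prescribed field and potential]\label{t:fixed}
Let $X$ be as above and let $V$ be a periodic potential with real algebraic values. Suppose that the only lattice points on the boundary of $\cP$ are its vertices. Suppose also that for one $\lambda\in\bbC$, the determinant of the Bloch matrix of $\Delta_{\chi_0}+V-\lambda$ has Newton polygon $\cP$ and has no singular zero in $(\bbC^*)^2$. Then $\Delta_{\sigma_\theta}+V$ has nowhere dense spectrum for almost every $\theta$.
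\end{theorem}

The proof runs as follows. Using the theory of analytic cocycles of Avila, Jitomirskaya and Sadel \cite{AJS}, we show that an interval in the spectrum forces a certain combination $\Phi$ of logarithms of Fuglede--Kadison determinants to vanish. The function $\Phi$ is of Gevrey class in the flux. If it vanishes on a set of positive measure, it is therefore superexponentially small at many fractions with the same prime denominator $q$. At these fractions the bands touch, up to a superexponentially small error, and a resultant with coefficients in a cyclotomic field has many very small conjugates. A congruence modulo $q$ with the operator at zero field shows that this resultant is not zero. Its norm then gives a contradiction.

The use of rational approximants to open gaps goes back to \cite{BS,CEY}. Lower bounds coming from the norm of an algebraic integer are the tool of \cite{MY}, following \cite{Lu,Fa}. Our congruence is in the spirit of the curvatures of $q$-difference equations \cite{DV}. Nondegeneracy conditions on the faces of a Newton polytope have been applied to Bloch varieties in \cite{FS}.

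Section~\ref{s:dml} sets up the operators and studies them at zero field. Section~\ref{s:proofs} proves both theorems, apart from one lemma at rational flux whose proof occupies Section~\ref{s:ant}. Section~\ref{s:cons} contains consequences and examples.

\section{The magnetic Laplacian on a periodic graph}\label{s:dml}

Identify the vertex set with $\{1,\dots,N\}\times\bbZ^2$. For an edge $e$ from $(i,m)$ to $(j,m+n)$, put
\begin{equation}\label{e:sigma}
\sigma(e)=\chi(e)\,e^{i\pi\theta\, m\wedge n},
\end{equation}
where $\chi$ is a periodic weight function. Every weakly invariant weight function is equivalent to one of this form. Indeed, as $X$ is connected, the two generating magnetic translations commute up to a constant. Dividing by $e^{i\pi\theta\,m\wedge n}$ for a suitable $\theta$ makes them commute, and the quotient is then equivalent to a periodic weight function. The map $(\theta,\chi)\mapsto[\sigma]$ is thus a continuous homomorphism of a torus onto the group of gauge classes, and it carries Haar measure to Haar measure.

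Define unitaries on $\ell^2(\bbZ^2)$ by $(W_\theta(n)f)(m)=e^{i\pi\theta\,m\wedge n}f(m+n)$. They satisfy
\begin{equation}\label{e:weyl}
W_\theta(n)W_\theta(n')=e^{i\pi\theta\,n\wedge n'}W_\theta(n+n')
\end{equation}
and generate the rotation algebra $\mathcal A_\theta$. The faithful trace on $M_N(\mathcal A_\theta)$ is $\tau(\sum T_n\otimes W_\theta(n))=\Tr T_0$. Our operator is a finite sum
\[
H=H_{\theta,w}=\Delta_\sigma+V=\sum_nC_n(\theta,w)\otimes W_\theta(n),
\]
where $w$ lies in a parameter space $\cW$. We treat two families together.
\begin{itemize}
\item[(I)] The parameter is $w=(\chi,V)\in\cW=\bbT^a\times\bbR^N$, where $a$ is the number of edge orbits.
\item[(II)] The space $\cW$ is a point of measure one, and $H$ satisfies the hypotheses of Theorem~\ref{t:fixed}.
\end{itemize}
In (II) write $\mathbf x(i,m)=\mathbf x_i+m$. The gauge function $e^{i\pi\theta\,m\wedge\mathbf x_i}$ brings \eqref{e:uniform} to the form \eqref{e:sigma} with $\chi(e)=\chi_0(e)e^{i\pi\theta\kappa(e)}$, where $\kappa(e)=\mathbf x_i\wedge\mathbf x_j+(\mathbf x_i+\mathbf x_j)\wedge n$ is rational. So in both families there are a positive integer $\ell$ and a number field $K$ such that the entries of $C_n$ are polynomials over $K$ in $e^{\pm i\pi\theta/\ell}$ and the variables $\chi^{\pm1},V$ of $\cW$.

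Let $\mu_{\theta,w}$ be the spectral measure of $H$ with respect to $\tau$. Its distribution function is the spectral density function and its support is $\spec H$. It depends weakly continuously on $(\theta,w)$, because its moments are continuous. For $\xi\in\bbR^2$ put
\[
H^\xi=\sum_ne^{n\cdot\xi}C_n\otimes W_\theta(n).
\]
All of this is compatible with changes of basis in $SL_2(\bbZ)$.

\subsection{The Newton polygon}
An \emph{arc} is either a triple $(i,j,n)$ given by an oriented edge as above, or one of the $N$ \emph{diagonal arcs} $(i,i,0)$. A \emph{cover} is a set of $N$ arcs in which each index occurs once in the first place and once in the second. Its \emph{label} is the sum of the vectors $n$. Then $\cP$ is the convex hull of the labels of covers. It is symmetric about $0$. Since $X$ is connected, the labels span $\bbR^2$, so $0$ is an interior point. Put $A=\cP\cap\bbZ^2$.

Let $0\ne g\in\bbZ^2$. By duality for the assignment problem, there are integers $\alpha_i,\beta_j$ with
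\begin{equation}\label{e:dual}
n\cdot g\le\alpha_i+\beta_j\ \text{ for every arc }(i,j,n),\qquad
\sum_i(\alpha_i+\beta_i)=\max_{n\in\cP}n\cdot g .
\end{equation}
A cover attains the maximum exactly when equality holds on all its arcs. The maximum is positive, so the inequality is strict on some diagonal arc. Hence for each side $\Gamma$ of $\cP$ there is an index $i(\Gamma)$ whose diagonal arc belongs to no cover with label on $\Gamma$.

Suppose that $\theta$ is rational with denominator $q$. The matrices
\[
(\rho(n)f)(k)=e^{i\pi\theta n_1n_2}e^{2\pi i\theta n_2k}f(k+n_1),\qquad k\in\bbZ/q\bbZ,
\]
satisfy \eqref{e:weyl}. The \emph{Bloch matrix} of $T=\sum T_n\otimes W_\theta(n)$ is
\[
T(z)=\sum_nz_1^{n_1}z_2^{n_2}\,T_n\otimes\rho(n).
\]
For $z\in\bbT^2$ this is a $*$-representation, and $\tau(T)=q^{-1}\int_{\bbT^2}\Tr T(z)$. Conjugation by the $\rho(m)$ multiplies $z_1,z_2$ by arbitrary $q$th roots of unity. So $\det T(z)$ is a Laurent polynomial in $s=z_1^q$ and $t=z_2^q$, of degree bounded independently of $q$. A change of basis in $\bbZ^2$ changes it only by a monomial substitution and a rescaling of $s,t$ by constants of modulus one. Write
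\[
P(s,t,\lambda)=\det(\lambda-H(z))=\sum_{n\in A}a_n(\lambda,w)\,s^{n_1}t^{n_2}.
\]
The exponents lie in $A$ for the following reason. A term of the determinant projects to a multiset of arcs in which each index occurs $q$ times in each place, and by K\"onig's theorem this is a union of $q$ covers. The same argument gives
\begin{equation}\label{e:cut}
\text{if $n$ lies on the side $\Gamma$, then $a_n$ does not involve $V_{i(\Gamma)}$.}
\end{equation}
A superscript $0$ will refer to $\theta=0$, $q=1$.

\begin{definition}
A vector $a\in\bbC^A$ is \emph{nondegenerate} if, for every face $F$ of $\cP$ including $\cP$ itself, the polynomial $\sum_{n\in F}a_ns^{n_1}t^{n_2}$ has no singular zero in $(\bbC^*)^2$.
\end{definition}

The principal $A$-determinant $E_A$ is a polynomial on $\bbC^A$ with integer coefficients which is nonzero exactly at the nondegenerate vectors \cite[Ch.~10, \S1]{GKZ}. The coefficients along a side $\Gamma$, taken in order, define a polynomial in one variable, the \emph{side polynomial}. Let $G_\Gamma(a)$ be the product of its discriminant and its two end coefficients. The conditions for the proper faces of $\cP$ say that $G_\Gamma(a)\ne0$ for all $\Gamma$.

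\subsection{Zero field}
The next lemma is known; see \cite{HL} for the first assertion and \cite{BMW} for a much stronger form of the second. We include the short proof.

\begin{lemma}\label{l:irr}
Let $B$ be a complex $N\times N$ matrix whose directed graph of nonzero entries is strongly connected. Then $f(u)=\det(\diag(u)-B)$ is irreducible, and the singular locus of $\{f=0\}$ has codimension at least $3$ in $\bbC^N$.
\end{lemma}

\begin{proof}
Subscripts on $f$ denote derivatives. For $i\ne j$, Jacobi's identity says that $f_if_j-ff_{ij}$ is the product of the $(i,j)$ and $(j,i)$ entries of the adjugate of $\diag(u)-B$. Each of these is a signed sum, over simple paths joining $i$ and $j$, of the weight of the path times the complementary principal minor. A shortest path is determined by its set of vertices, so the product of the variables off such a path has a nonzero coefficient. Thus $f_if_j\ne ff_{ij}$. Since $f$ has degree one in each variable, the factors in a factorization would involve disjoint sets of variables. Taking $u_i,u_j$ from different factors would give $f_if_j=ff_{ij}$. Hence $f$ is irreducible.

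The set $\{f=f_i=0\}$ therefore has codimension at least $2$. It is invariant under translation in $u_i$, and it contains the singular locus. A component of the singular locus of codimension $2$ would be a component of this set for every $i$. It would then be invariant under all translations, which is absurd.
\end{proof}

Let $\cK_i\in M_N(\mathcal A_\theta)$ be the matrix whose columns are the $i$th columns of $1,H,\dots,H^{N-1}$.

\begin{lemma}\label{l:zero}
In both families, $E_A(a^0(\lambda,w))$ is a nonzero polynomial. In family \textup{(I)} each $\det\cK_i^0(z)$ is a nonzero polynomial in $(z,w)$, and for generic $w$ there is no $\lambda$ with $P^0(\cdot,\cdot,\lambda)\equiv0$.
\end{lemma}

\begin{proof}
In (II) the first assertion is the hypothesis, since the side polynomials are linear. Consider (I), and let all the variables be complex. Put $u_i=\lambda-\deg(i)-V_i$, so that $P^0=\det(\diag(u)-B(z))$. Fix $\chi$. As $X$ is connected, Lemma~\ref{l:irr} applies to $B(z)$ for $z$ outside a curve. For the remaining $z$ the polynomial is still squarefree in $u$, so its singular locus has codimension at least $2$. The singular locus of the hypersurface $\{P^0=0\}\subset\bbC^N\times(\bbC^*)^2$ thus has dimension at most $N-1$. By generic smoothness of the projection to $\bbC^N$, the polynomial $P^0$ has no singular zero in $(\bbC^*)^2$ for generic $u$.

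It remains, for the first assertion, to find for each side $\Gamma$ one point $(\chi,u)$ with $G_\Gamma(a^0)\neq0$. Take $\chi(e)=x^{h_e}$ and $u_i=x^{h_i}$ with $x\to+\infty$, where $h_{\overline e}=-h_e$, $h_i>0$, and the exponents are otherwise generic. Each cover with label on $\Gamma$ contributes $\pm x^h$ to one coefficient of the side polynomial. Consider the upper convex envelope of the points (position on $\Gamma$, height $h$). A cover containing both $e$ and $\overline e$ lies strictly below the envelope, since the pair may be replaced by two diagonal arcs. Any other cover is determined by its exponent vector, whose entries are $0$ or $1$ for the $u_i$, and $0$ or $\pm1$ for the $\chi(e)$.

By genericity, distinct such covers give distinct points. Moreover, three of these points can be collinear on the envelope only if one exponent vector is a strict convex combination of the other two. Every arc of the first cover would then belong to both the others, and the three covers would coincide. So each edge of the envelope carries exactly two covers, and its polynomial is a binomial. By the Newton polygon method, for large $x$ the end coefficients are nonzero and all the roots are simple.

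If $\det\cK_i^0(z)=0$, then $H^0(z)$ has a left eigenvector whose $i$th entry vanishes. Then $P^0$ and $\partial P^0/\partial u_i$ have a common zero on the line $\lambda\mapsto u$. For generic $z$ their common zeros have codimension at least $2$, and this line misses them for generic $V$. Finally, $P^0$ is irreducible in $u$ for generic $z$, has leading term $u_1\cdots u_N$, and depends on $z$ for generic $\chi$. Its coefficients $a_n^0$ therefore have no common factor in $\bbC[u]$, and a generic line $\lambda\mapsto u$ misses their common zeros as well.
\end{proof}

\section{Proofs of the main theorems}\label{s:proofs}

The letters $C,c$ denote positive constants which may change from line to line. They never depend on the denominator $q$. A function is \emph{Gevrey} if its $k$th derivatives are locally bounded by $C^{k+1}(k!)^{5/4}$. There are Gevrey cutoff functions.

\begin{lemma}\label{l:gev}
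Let $T=\sum T_n\otimes W_\theta(n)$ be a finite sum whose coefficients are Laurent polynomials of bounded degree in $e^{i\pi\theta/\ell}$, depending continuously on some further real parameters.
\begin{itemize}
\item[(i)] Invertibility of $T$ is an open condition on $\theta$ and the parameters, and $\|T^{-1}\|$ is locally bounded.
\item[(ii)] If $T=T^*$ and $f$ is Gevrey, then $h=\tau(f(T))$ is continuous and satisfies $|\partial_\theta^kh|\le C^{k+1}(k!)^{5/2}$, locally uniformly. The same holds for $h=\tau\log|T|$ where $T$ is invertible, whether or not $T=T^*$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) At a point where $T$ is invertible, choose a finite sum $S$ with $\|1-TS\|\le1/2$. The element $(1-TS)^k$ has $O(k^2)$ coefficients, each of norm at most $2^{-k}$. For some $k$ the sum of these norms is less than $1/2$. This persists at nearby points, if the coefficients of $S$ are kept fixed. So $T$ has a uniformly bounded right inverse there, and it is an inverse because the trace is faithful.

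(ii) On an interval containing the spectrum of $T$ for all real $\theta$, expand $f=\sum f_j$ in Chebyshev polynomials. The Gevrey bound gives $\sup|f_j|\le Ce^{-cj^{4/5}}$. By \eqref{e:weyl}, $\tau(f_j(T))$ is a trigonometric polynomial in $\pi\theta/\ell$ of degree $O(j^2)$. Bernstein's inequality gives
\[
|\partial_\theta^kh|\le C\sum_j(Cj^2)^ke^{-cj^{4/5}}\le C^{k+1}(k!)^{5/2}.
\]
For the last assertion apply this to $T^*T$, cutting off the logarithm below the local lower bound supplied by (i).
\end{proof}

We need two results on analytic cocycles. For $\theta\in\bbR$ and an analytic map $S:\bbR/\bbZ\to M_D(\bbC)$, put $S_j(x)=S(x+(j-1)\theta)\cdots S(x)$ and
\[
L^k(\theta,S)=\gamma_1+\dots+\gamma_k=\lim_{j\to\infty}\frac1j\int\log\|\Lambda^kS_j(x)\|\,dx,\qquad L^0=0 .
\]
The matrices $S(x)$ may be singular, and the exponents $\gamma_k$ may be $-\infty$.

\begin{theorem}[{\cite[Theorems 1.5 and 1.2]{AJS}}]\label{t:ajs}
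Let $\theta$ be irrational.
\begin{itemize}
\item[(a)] Each $\gamma_k$ is jointly continuous in the frequency and the analytic cocycle at $(\theta,S)$.
\item[(b)] Suppose $1\le k<D$, $\gamma_k>\gamma_{k+1}$, and $y\mapsto L^k(\theta,S(\cdot+iy))$ is affine near $0$. Then there is a continuous invariant dominated splitting $\bbC^D=E^+\oplus E^-$ with $\dim E^+=k$.
\end{itemize}
\end{theorem}

To apply them we construct a transfer matrix. Let $v$ be a vertex of $\cP$, and choose a basis of $\bbZ^2$ in which $v$ is the only point of $\cP$ maximizing $n_1$. For $x\in\bbR$ the formula
\[
(\pi_x(W_\theta(n))\psi)(k)=e^{i\pi\theta n_1n_2}e^{2\pi in_2(x+k\theta)}\psi(k+n_1)
\]
defines a representation on $\ell^2(\bbZ)$. It is faithful for irrational $\theta$, as $\mathcal A_\theta$ is then simple. Take $g=(1,0)$ in \eqref{e:dual}. In $\pi_x(H-\lambda)\psi$, shift the $i$th row by $\alpha_i$ and the $j$th unknown by $\beta_j$. The operator becomes
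\[
\phi\longmapsto\sum_{l=0}^LB_l(x+k\theta)\,\phi(k-l),
\]
where the $B_l$ are matrices of trigonometric polynomials. We take $L$ so large that $B_L=0$. Only covers with label $v$ contribute to $\det B_0$, so
\[
\det B_0(x)=b_v(\theta,w,\lambda)\,e^{2\pi iv_2x}.
\]
Here $b_v$ is a polynomial in $e^{\pm i\pi\theta/\ell}$, $w$ and $\lambda$, of degree at most $N$ in $\lambda$. At $\theta=0$ it is $\pm a_v^0$, which is a nonzero polynomial by Lemma~\ref{l:zero}. Where $b_v\ne0$, the block companion matrix $S(x)$ of this recurrence is entire in $x$, of size $LN$, and singular. For $\theta$ rational with denominator $q$, block elimination gives the Floquet identity
\begin{equation}\label{e:floq}
P(s,t,\lambda)=\zeta\,b_v^q\,s^{v_1}t^{v_2}\det\bigl(1-s^{-1}S_q(x)\bigr),\qquad t=e^{2\pi iqx},\quad|\zeta|=1 .
\end{equation}
In particular $a_v=\zeta b_v^q$. This identity of polynomials in $\lambda$ holds also at the zeros of $b_v$.

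\begin{proposition}\label{p:struct}
For almost every $(\theta,w)$ the following holds. Every open interval contains a closed interval $J$ with distinct rational ends, for which there are a primitive vector $g\in\bbZ^2$, not normal to a side of $\cP$, and a rational $r>0$, such that for all $\lambda\in J$
\begin{gather}
H^{\eta g}-\lambda\ \text{ is invertible for }r\le\eta\le2r,\label{e:inv}\\
\tau\log|H-\lambda|=2\,\tau\log|H^{rg}-\lambda|-\tau\log|H^{2rg}-\lambda| .\label{e:affine}
\end{gather}
\end{proposition}

\begin{proof}
Fix a vertex $v$ and a basis as above. For almost every $(\theta,w)$, the flux is irrational and $b_v(\theta,w,\cdot)$ has finitely many zeros. Fix such a point, and exclude these values of $\lambda$. For $\lambda\in\bbC$ and $\xi\in\bbR^2$ put
\[
R(\lambda,\xi)=\log|b_v|+v\cdot\xi+\max_{0\le k\le LN}\Bigl(L^k\bigl(\theta,S(\cdot-i\xi_2/2\pi)\bigr)-k\xi_1\Bigr).
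\]
This is finite, and it is continuous by Theorem~\ref{t:ajs}(a).

Define $R$ in the same way at a nearby rational flux with denominator $q$. There $L^k=q^{-1}\int\log m_k$, where $m_k(x)$ is the product of the $k$ largest moduli of eigenvalues of $S_q$. By \eqref{e:floq} and Jensen's formula, moving the maximum over $k$ inside the integral turns $R$ into $q^{-1}\int_{\bbT^2}\log|P(e^{q\xi_1}s,e^{q\xi_2}t,\lambda)|=\tau\log|H^\xi-\lambda|$. So $R$ is at most this quantity. In the other direction, the coefficient of $s^{-k}$ in $\det(1-s^{-1}S_q)$ is $O(m_k)$. For Laurent polynomials of bounded degree, the Mahler measure and the largest coefficient agree up to bounded factors. Hence at rational flux
\begin{equation}\label{e:trop}
\begin{aligned}
R(\lambda,\xi)&=\tau\log|H^\xi-\lambda|+O(1/q)\\
&=\max_{n\in A}\bigl(q^{-1}\log|a_n|+n\cdot\xi\bigr)+O(1/q).
\end{aligned}
\end{equation}

Now let the rational flux tend to $\theta$ and use Theorem~\ref{t:ajs}(a). The second line of \eqref{e:trop} shows that $R(\lambda,\cdot)$ is a maximum of finitely many affine functions. The first line and Lemma~\ref{l:gev} show that $R(\lambda,\xi)=\tau\log|H^\xi-\lambda|$ whenever $H^\xi-\lambda$ is invertible. This applies to $\xi=0$ and nonreal $\lambda$. By continuity of $R$ and monotone convergence, $R(\lambda,0)=\tau\log|H-\lambda|$ for real $\lambda$ too.

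We claim that $H^\xi-\lambda$ is invertible if $R(\lambda,\cdot)$ is affine near $\xi$. The slope in $\xi_1$ determines the maximizing index $k$, which is therefore unique and constant near $\xi$. Also $k<LN$, because $S$ is singular. So $L^k$ is affine near $\xi_2$ and $\gamma_k>\xi_1>\gamma_{k+1}$, the first inequality being absent when $k=0$. Theorem~\ref{t:ajs}(b) gives a dominated splitting, and for $k=0$ we take $E^+=0$. By unique ergodicity of the rotation, $e^{-\xi_1}S(\cdot-i\xi_2/2\pi)$ expands $E^+$ and contracts $E^-$ at uniform exponential rates. Up to a constant conjugacy, this is the companion matrix of $\pi_x(H^\xi-\lambda)$. That operator is therefore invertible on $\ell^2$, and the claim follows as $\pi_x$ is faithful.

For each real $\lambda$, the function $R(\lambda,\cdot)$ is affine on a small open sector with apex $0$. Choose $g$ and $r$ as in the statement with $(0,2r]g$ inside this sector. Then \eqref{e:inv} holds, and $R(\lambda,0)=2R(\lambda,rg)-R(\lambda,2rg)$. For given $(g,r)$ the first condition on $\lambda$ is open and the second is relatively closed. There are countably many pairs $(g,r)$, so Baire's theorem finishes the proof.
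\end{proof}

Fix a triple $(g,r,J)$ of this kind. Let $J_0$ be the open middle third of $J$. Choose a Gevrey function $\varphi\ge0$, supported in $J$ and equal to $1$ near the closure of $J_0$. Let $\Omega\subset\bbR\times\cW$ be the open set on which \eqref{e:inv} holds for all $\lambda\in J$. On $\Omega$ define
\[
\Phi(\theta,w)=\int\varphi(\lambda)\Bigl(\tau\log|H-\lambda|-2\tau\log|H^{rg}-\lambda|+\tau\log|H^{2rg}-\lambda|\Bigr)d\lambda .
\]
The first term integrates to $\tau(f(H))$, where $f=\varphi*\log|\cdot|$ is Gevrey. By Lemma~\ref{l:gev}, $\Phi$ is continuous and
\begin{equation}\label{e:gev}
|\partial_\theta^k\Phi|\le C^{k+1}(k!)^{5/2}\quad\text{locally uniformly on }\Omega .
\end{equation}

The arithmetic part of the argument is contained in the next lemma.

\begin{lemma}\label{l:key}
Let $U=U_1\times U_2\subset\Omega$ be compact, where $U_1$ is an interval of length less than $1$, and suppose that $\mu_{\theta,w}(J_0)$ is bounded below by a positive constant on $U$. Let $c_0>0$. For a prime $q$ and $q\nmid p$, call $\theta=2\ell p/q\in U_1$ \emph{bad} if
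\[
|\Phi(\theta,w)|\le\exp(-q^{5/4})
\]
for all $w$ in a subset of $U_2$ of measure at least $c_0$. For all large primes $q$, at most $Cq^{3/4}$ of these fractions are bad.
\end{lemma}

The proof is given in Section~\ref{s:ant}.

\begin{theorem}\label{t:nd}
In both families, $\spec H_{\theta,w}$ is nowhere dense for almost every $(\theta,w)$.
\end{theorem}

\begin{proof}
Suppose that $\spec H$ contains an interval, and that Proposition~\ref{p:struct} holds at $(\theta,w)$. Then for one of countably many triples $(g,r,J)$, the point $(\theta,w)$ lies in the Borel set
\[
Z=\{(\theta,w)\in\Omega:\ \Phi(\theta,w)=0,\ \mu_{\theta,w}(J_0)>0\}.
\]
It suffices to show that each $Z$ is null.

Suppose not. The function $\mu_{\theta,w}(J_0)$ is lower semicontinuous, so there is a small box $U$ as in Lemma~\ref{l:key} whose interior meets $Z$ in positive measure. Replace $Z$ by this intersection. Discard the null set of points $(\theta,w)$ at which $\theta$ is isolated in its slice $\{\theta':(\theta',w)\in Z\}$. At the remaining points all $\theta$-derivatives of $\Phi$ vanish, by Rolle's theorem. For $(\theta,w)\in Z$ and $\theta+h\in U_1$, Taylor's formula and \eqref{e:gev} give
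\begin{equation}\label{e:flat}
|\Phi(\theta+h,w)|\le\inf_kC^{k+1}(k!)^{3/2}|h|^k\le C\exp(-c|h|^{-2/3}).
\end{equation}

By Fubini's theorem there are $c_0>0$ and a set $\Theta$ of positive measure such that $\{w:(\theta,w)\in Z\}$ has measure at least $c_0$ for each $\theta\in\Theta$. The theorem of Duffin and Schaeffer \cite{DS} implies that if $\sum\psi(q)$ diverges over the primes, then almost every real $x$ satisfies $|x-p/q|<\psi(q)/q$ for infinitely many reduced fractions with $q$ prime. So almost every $\theta\in\Theta$ satisfies
\[
|\theta-2\ell p/q|<q^{-19/10}
\]
for infinitely many primes $q$, with $q\nmid p$. Since $\frac23\cdot\frac{19}{10}>\frac54$, the estimate \eqref{e:flat} shows that these fractions are bad when $q$ is large.

By Lemma~\ref{l:key}, the points within $q^{-19/10}$ of a bad fraction with denominator $q$ have total measure $O(q^{3/4-19/10})$. This is summable in $q$. The Borel--Cantelli lemma shows that $\Theta$ is null, a contradiction.
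\end{proof}

For family (II) this is Theorem~\ref{t:fixed}.

\begin{proof}[Proof of Theorem~\ref{t:main}]
By Theorem~\ref{t:nd} it remains to exclude isolated points, for which we use the dimension count of \cite{MY,MSY}. The spectral projection of an isolated point has positive trace. The restrictions of the eigenfunctions to a box of side $L$ then span a space of dimension at least $cL^2$. Only $O(L)$ vertices lie within distance $2$ of the boundary of the box. So for large $L$ some eigenfunction vanishes on these vertices but not on the whole box, and its truncation is a finitely supported eigenfunction.

Fix a finite set $F$ of vertices. The existence of a nonzero $\psi$ supported in $F$, with $H\psi$ proportional to $\psi$, is a Zariski closed condition on $(e^{i\pi\theta},\chi,V)$. At $\theta=0$ it implies $P^0(\cdot,\cdot,\lambda)\equiv0$ for some $\lambda$, which fails for generic $w$ by Lemma~\ref{l:zero}. The condition therefore defines a proper subvariety, and hence a null set of real parameters. There are countably many $F$.
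\end{proof}

\section{A lower bound at rational flux}\label{s:ant}

We now prove Lemma~\ref{l:key}. Choose the basis so that $g=(1,0)$. Then $\cP$ has no vertical side. Let $d=\max_{\cP}n_1$. Throughout, $q$ is a large prime and $\theta=2\ell p/q$ with $q\nmid p$. Thus $\omega=e^{i\pi\theta/\ell}$ is a primitive $q$th root of unity, and all entries of the matrices $\rho(n)$ are zero or powers of $\omega$. Put
\[
\cE(\lambda,w)=E_A(a(\lambda,w)),\qquad D(t,\lambda,w)=\operatorname{Disc}_s\bigl(s^dP(s,t,\lambda)\bigr),
\]
where the discriminant is taken in degree $2d$.

The coefficients of $P$, $\cE$ and $D$ lie in $K(\omega)$, with a common denominator at most $e^{Cq}$. Their degrees in $\lambda$ and $w$ are $O(q)$. Under any embedding of $K(\omega)$ in $\bbC$, the $Nq\times Nq$ matrix $\lambda-H(z)$ has bounded norm when all the variables have modulus one. By Cauchy's estimate, all conjugates of all these coefficients are at most $e^{Cq}$ in modulus. Since $q$ is large, $K\cap\bbQ(\omega)=\bbQ$. The polynomials belonging to the different values of $p$ modulo $q$ are therefore conjugate over $K$.

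\subsection{Reduction to zero field}

\begin{lemma}\label{l:frob}
The polynomials $\cE$, $G_\Gamma(a(\lambda,w))$ and $D$ are nonzero. In family \textup{(I)}, so are the polynomials $\det\cK_i(z)$. Moreover, if $D(\cdot,\lambda,w)\equiv0$ at a point $(\lambda,w)$, then $G_\Gamma(a(\lambda,w))=0$ for some side $\Gamma$.
\end{lemma}

\begin{proof}
Let $\mathfrak p$ be a prime of $K(\omega)$ above $q$. Then $\omega\equiv1$ modulo $\mathfrak p$, so $\rho(n)\equiv\Sigma^{n_1}$, where $\Sigma$ is the cyclic shift. In characteristic $q$ we have $(\Sigma-1)^q=0$, so $\Sigma$ is conjugate to a triangular matrix with ones on the diagonal. Let $T$ be $\lambda-H$ or $\cK_i$. It follows that $T(z)$ is conjugate modulo $\mathfrak p$ to a block triangular matrix with $q$ diagonal blocks $T^0(z)$. Hence
\[
\det T(z)\equiv\bigl(\det T^0(z)\bigr)^q\pmod{\mathfrak p}.
\]
In particular $a_n\equiv(a_n^0)^q$. As $E_A$ has integer coefficients, $\cE\equiv E_A(a^0)^q$. The fixed polynomials $E_A(a^0)$ and $\det\cK_i^0$ are nonzero by Lemma~\ref{l:zero}, so they are nonzero modulo $\mathfrak p$ for large $q$. Thus $\cE$ and $\det\cK_i$ are nonzero, and so is each $G_\Gamma(a)$.

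Suppose that no $G_\Gamma(a)$ vanishes at $(\lambda,w)$. As $t\to\infty$, the $2d$ roots of $s^dP$ have the form $(c+o(1))t^\gamma$. The exponent $\gamma$ is given by an upper side of $\cP$, and $c$ is a root of the corresponding face polynomial at $t=1$. These roots $c$ are simple, so the pairs $(c,\gamma)$ are distinct. Hence $D\ne0$ for large $t$. This proves the remaining assertions.
\end{proof}

\subsection{Band edges}
For $w\in\cW$, let $\lambda_j(k,y,w)$ be the eigenvalues of $H(e^{ik/q},e^{iy/q})$ in increasing order. They are $2\pi$-periodic in $k$ and $y$, with Lipschitz constant $O(1/q)$. Put
\[
M_j(y,w)=\max_k\lambda_j(k,y,w).
\]
The next lemma says that when $\Phi$ is very small, many band edges are almost singular points of the Fermi curve.

\begin{lemma}\label{l:edge}
Suppose $(\theta,w)\in U$ and $|\Phi(\theta,w)|\le\exp(-q^{5/4})$. For every real $y$ there are at least $cq$ distinct numbers $\lambda=M_j(y,w)\in J$ with
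\[
D(e^{iy},\lambda,w)=0,\qquad|\cE(\lambda,w)|\le\exp(-cq^{5/4}).
\]
\end{lemma}

\begin{proof}
Write $\eta=(y,\lambda)$ and $f(k,\eta)=P(e^{ik},e^{iy},\lambda)$. This is a trigonometric polynomial of degree at most $d$ in $k$, and it is real for real arguments. Choose $\Lambda=e^{Cq}$ to bound the derivatives of $f$ of order at most $4$ for $|\im k|\le1$, $y\in\bbR$ and $\lambda\in J$. By Lemma~\ref{l:gev}(i), $(H^{rg}-\lambda)^{-1}$ is bounded on $U\times J$. So $|P|\ge e^{-Cq}$ on $|s|=e^{qr}$, $|t|=1$, and we may also assume that $\max_{k\in\bbR}|f(k,\eta)|\ge1/\Lambda$.

\emph{Step 1.} By \eqref{e:inv}, $P(\cdot,e^{iy},\lambda)$ has no zeros with $e^{qr}\le|s|\le e^{2qr}$. Jensen's formula gives
\[
\Phi(\theta,w)=\frac1{2\pi q}\iint\varphi(\lambda)\sum_{\substack{P(s,e^{iy},\lambda)=0\\1<|s|<e^{qr}}}\log|s|\ dy\,d\lambda .
\]
Let $\beta(\eta)$ be the largest value of $|\im k|$ at a zero of $f(\cdot,\eta)$ with $|\im k|\le1$, or $0$ if there is no such zero. The zeros are symmetric about the real axis, and $qr>1$. Hence
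\begin{equation}\label{e:beta}
\iint\varphi(\lambda)\beta(\eta)\,d\eta\le2\pi q\exp(-q^{5/4}).
\end{equation}

\emph{Step 2.} Suppose that $f=f_k=0$ at a real point $(k_0,\eta_0)$ whose energy is within $O(1/q)$ of $J_0$. Put $\alpha=|\nabla_\eta f(k_0,\eta_0)|\le\Lambda$. We show that
\begin{equation}\label{e:grad}
\alpha\le\exp(-cq^{5/4}).
\end{equation}
We may assume that $\alpha>0$ and, changing the sign of $f$ if necessary, that $f_{kk}(k_0,\eta_0)\ge0$. Put $\delta=\varepsilon(\alpha/\Lambda)^{2d}\Lambda^{-2}$, where $\varepsilon>0$ is small and depends only on $d$. Let $\mathbb D$ be the disc of radius $\alpha\delta/4\Lambda$ centred at $\eta_0+\delta\nabla_\eta f/\alpha$. On $\mathbb D$ we have $\varphi=1$. For $\eta\in\mathbb D$, Taylor's formula gives, at the point $(k_0,\eta)$,
\[
\alpha\delta/2\le f\le2\Lambda\delta,\qquad|f_k|\le2\Lambda\delta,\qquad f_{kk}\ge-2\Lambda\delta .
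\]

Let $k_j$ be the zeros of $f(\cdot,\eta)$ modulo $2\pi$, with $|\re(k_0-k_j)|\le\pi$. There are at most $2d$ of them. Put $x_j=2\sin\frac12(k_0-k_j)$. Factoring $f$ and differentiating $\log f$ twice, we get
\begin{equation}\label{e:lag}
\sum_jx_j^{-2}=(f_k/f)^2-f_{kk}/f\le20(\Lambda/\alpha)^2 .
\end{equation}
The factorization also gives $|f(k_0,\eta)|\ge c\Lambda^{-1}\prod_j\min(1,|x_j|)$. So $x_*=\min|x_j|$ satisfies $x_*\le C\varepsilon^{1/2d}\alpha/\Lambda$. For small $\varepsilon$, the right side of \eqref{e:lag} is less than $x_*^{-2}/4$.

The terms of \eqref{e:lag} with $|x_j|>\sqrt{8d}\,x_*$ contribute at most $x_*^{-2}/4$ in modulus. If every other term had $\re x_j^{-2}\ge|x_j|^{-2}/2$, the sum would be at least $x_*^{-2}/4$. So some $j$ has $|x_j|\le\sqrt{8d}\,x_*$ and $|\im x_j|>|x_j|/2$. As $x_j$ is small, this gives
\[
1\ge|\im k_j|\ge\tfrac14|k_0-k_j|\ge\frac{f(k_0,\eta)}{4\Lambda}\ge\frac{\alpha\delta}{8\Lambda}.
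\]
Thus $\beta\ge\alpha\delta/8\Lambda$ on $\mathbb D$. By \eqref{e:beta}, $(\alpha\delta/\Lambda)^3\le Cq\exp(-q^{5/4})$, and \eqref{e:grad} follows.

\emph{Step 3.} Since $\mu_{\theta,w}(J_0)\ge c$, at least $cq$ of the functions $\lambda_j(\cdot,\cdot,w)$ take a value in $J_0$. All values of such a function lie within $O(1/q)$ of $J_0$. Fix $y$, let $k_0$ maximize $\lambda_j(\cdot,y,w)$, and put $\lambda=M_j(y,w)$. If this eigenvalue is simple, then $\lambda_j$ is differentiable at $k_0$ with derivative zero. If it has multiplicity $m\ge2$, then $f(\cdot,y,\lambda)$ vanishes to order at least $m$ at $k_0$. In either case $f=f_k=0$, so $D(e^{iy},\lambda,w)=0$. The same count of orders shows that at most $2d$ indices $j$ give the same $\lambda$.

By \eqref{e:grad}, $P$ and both its derivatives in $s,t$ are at most $\exp(-cq^{5/4})$ in modulus at $(e^{ik_0},e^{iy})$. The set $A$ contains three affinely independent points. Changing the corresponding coefficients by $O(\exp(-cq^{5/4}))$, we can make $(e^{ik_0},e^{iy})$ a singular zero. The polynomial $E_A$ vanishes at the new coefficient vector, and its gradient is at most $e^{Cq}$ between the old vector and the new. This gives the bound on $\cE$.
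\end{proof}

Call $\lambda$ \emph{exceptional} for $w$ if $G_\Gamma(a(\lambda,w))=0$ for some side $\Gamma$. In general the number of exceptional energies can be of order $q$. Few of them, however, are band edges.

\begin{lemma}\label{l:exc}
For almost every $(y,w)$, at most $C$ distinct numbers $M_j(y,w)$ are exceptional for $w$.
\end{lemma}

\begin{proof}
In family (II), $G_\Gamma$ is the product of two vertex coefficients $a_v=\zeta b_v^q$. Each is nonzero by Lemma~\ref{l:frob}, and has at most $N$ distinct roots.

Consider family (I). Fix $\Gamma$ and put $i=i(\Gamma)$. By \eqref{e:cut}, the nonzero polynomial $G_\Gamma(a(\lambda,w))$ does not involve $V_i$. For almost every value of the other parameters it has finitely many roots $\lambda$. Each $M_j$ is continuous and nondecreasing in $V_i$, so its level sets are closed intervals. Discard the finitely many values of $V_i$ that are right ends of the level sets belonging to these roots. If now $M_j$ equals a root, then $M_j$ is constant on some interval $[V_i,V_i+\epsilon]$.

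Let $k$ maximize $\lambda_j$ at the left end of this interval. As a function of the potential, $\lambda_j(k,y,\cdot)$ is nondecreasing and at most $M_j$, so it is constant on the interval. Hence one of Rellich's analytic eigenvalue branches is constant. Its derivative is $\|\Pi_i\psi\|^2$, where $\psi$ is its normalized eigenvector and $\Pi_i$ is the projection onto the $q$ coordinates belonging to the $i$th vertex orbit. So $H(z)$ has an eigenvector $\psi$ with eigenvalue $M_j$ and $\Pi_i\psi=0$, where $z=(e^{ik/q},e^{iy/q})$. It follows that $\Pi_iH(z)^m\psi=0$ for all $m$, that is, $\cK_i(z)^*\psi=0$.

For a given $k$, different eigenvalues give independent vectors $\psi$. The corank of $\cK_i(z)$ is at most the order of vanishing of its determinant in $k$. This determinant is a Laurent polynomial in $s=e^{ik}$ of bounded degree. By Lemma~\ref{l:frob} it is not identically zero in $s$ for almost every $(y,w)$. So the sum of the coranks over all $k$ modulo $2\pi$ is bounded.
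\end{proof}

\subsection{The norm}

\begin{proof}[Proof of Lemma~\ref{l:key}]
Multiply $D$ and $\cE$ by a common denominator and by monomials in $t$ and $\chi$. They become ordinary polynomials with algebraic integer coefficients, and all the bounds above are preserved. Write $D=D_0D_1$, where $D_0\in K(\omega)[\lambda,w]$ is the greatest common divisor of the coefficients of the powers of $t$ in $D$. Normalize $D_0$ so that its lexicographically leading coefficient is $1$. By Gauss's lemma at each finite prime, $D_1$ has algebraic integer coefficients. Every conjugate of $D_0$ has Mahler measure at least $1$, so every conjugate of $D_1$ has Mahler measure at most $e^{Cq}$. The number of variables is fixed and the degrees are $O(q)$. Hence all conjugates of the coefficients of $D_1$ are at most $e^{Cq}$ \cite[Lemma 1.6.7]{BG}.

Consider the resultant
\[
\cR(t,w)=\Res_\lambda(D_1,\cE).
\]
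It is not zero, because $\cE$ is nonzero and independent of $t$, while $D_1$ has no nonconstant factor independent of $t$. It has degree $O(q^2)$. Its coefficients are algebraic integers, all of whose conjugates are at most $e^{Cq^2}$. The resultants for different $p$ are conjugate over $K$.

Suppose that $\theta=2\ell p/q$ is bad, and let $w$ range over a set of measure at least $c_0$ on which $\Phi$ is small. A root of $D_0(\cdot,w)$ is exceptional, by Lemma~\ref{l:frob}. So by Lemmas~\ref{l:edge} and \ref{l:exc}, for almost every such $(y,w)$ the polynomial $D_1(e^{iy},\cdot,w)$ has at least $cq$ roots at which $|\cE|\le\exp(-cq^{5/4})$. At every root $\lambda$ we have $|\cE|\le e^{Cq}\max(1,|\lambda|)^e$, where $e=\deg_\lambda\cE=O(q)$.

For almost every $(y,w)$ the leading coefficient of $D_1$ in $\lambda$ does not vanish. The resultant is then the $e$th power of this coefficient times the product of $\cE$ over the roots. The Mahler measure of $D_1(e^{iy},\cdot,w)$ is at most $e^{Cq}$. Therefore
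\[
|\cR(e^{iy},w)|\le\exp(Cq^2-cq^{9/4}).
\]
This holds on a subset of $\bbT\times U_2$ whose measure is bounded below. We apply the Remez inequality one variable at a time: a polynomial of degree $m$ that is bounded by $1$ on a subset of measure at least $c$ of a circle, or of a fixed interval, has coefficients bounded by $e^{C(m+1)}$. Since $m=O(q^2)$, every coefficient of $\cR$ is at most $\exp(-cq^{9/4})$ in modulus.

Fix a nonzero coefficient of $\cR$. It is an algebraic integer in $K(\omega)$, so its norm to $\bbQ$ has modulus at least $1$. This norm is a product of $O(q)$ conjugates, each at most $e^{Cq^2}$. Distinct bad fractions in $U_1$ have distinct $p$ modulo $q$, and each contributes a conjugate that is at most $\exp(-cq^{9/4})$. If there are $N_q$ bad fractions, then
\[
1\le\exp(Cq^3-cN_qq^{9/4}),
\]
and so $N_q\le Cq^{3/4}$.
\end{proof}

\section{Consequences and examples}\label{s:cons}

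The conclusion of Theorem~\ref{t:nd} is also typical in the sense of category.

\begin{corollary}
Let $X$ be as in Theorem~\ref{t:main}. The pairs $(\sigma,V)$ for which $\Delta_\sigma+V$ has nowhere dense spectrum form a dense $G_\delta$ set. Every DML on $X$ acquires infinitely many gaps after a suitable, arbitrarily small change of the parameters $(\theta,\chi)$ and of the periodic potential.
\end{corollary}

\begin{proof}
For each rational interval, the set of parameters for which the interval is not contained in the spectrum is open by Lemma~\ref{l:gev}(i). The intersection of these sets has full measure, so it is dense. The second assertion follows from Theorem~\ref{t:main}.
\end{proof}

\begin{corollary}
The DML of the kagome lattice in a uniform field has nowhere dense spectrum for almost every flux.
\end{corollary}

\begin{proof}
There are three vertex orbits. In a suitable gauge, the entries $(1,2)$, $(2,3)$ and $(3,1)$ of the Bloch adjacency matrix at zero field are $1+s$, $1+t/s$ and $1+1/t$. Listing the covers shows that $\cP$ is the hexagon with vertices $\pm(1,0)$, $\pm(0,1)$, $\pm(1,-1)$, which has no other lattice points on its boundary. With $x=4-\lambda$, the determinant is
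\[
\pm(x+2)\Bigl(x^2-2x-2-s-\frac1s-t-\frac1t-\frac st-\frac ts\Bigr).
\]
For $x\ne-2$ its Newton polygon is $\cP$. A nonconstant Laurent polynomial has finitely many critical values, so there is no singular zero for all but finitely many $x$. Theorem~\ref{t:fixed} applies.
\end{proof}

\subsection{A graph with an interval in the spectrum at every flux}
Take three layers of vertices $(i,m)$, with $i=0,1,2$ and $m\in\bbZ^2$. Let layer $0$ be the square lattice, and give layers $1$ and $2$ only their horizontal edges. Join $(0,m)$ to $(1,m)$ and to $(2,m)$. The resulting graph is connected. Take $\chi=1$ in \eqref{e:sigma}, and $V=0$. The functions with $f(0,m)=0$ and $f(1,m)=-f(2,m)$ form an invariant subspace, on which $\Delta_\sigma$ acts as $3-W_\theta(1,0)-W_\theta(-1,0)$. So the spectrum contains $[1,5]$ for every $\theta$.

It follows that Theorem~\ref{t:main} cannot hold for every $(\chi,V)$, and that Theorem~\ref{t:fixed} needs some hypothesis on the graph. Our argument does not decide whether, for typical $(\chi,V)$, every irrational flux gives a Cantor spectrum. Nor does it identify which gap labels occur.

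\begin{thebibliography}{GJY2}

\bibitem[AJ]{AJ} A. Avila and S. Jitomirskaya, \emph{The Ten Martini Problem}, Ann. of Math. 170 (2009), 303--342.

\bibitem[AJS]{AJS} A. Avila, S. Jitomirskaya and C. Sadel, \emph{Complex one-frequency cocycles}, J. Eur. Math. Soc. 16 (2014), 1915--1935; arXiv:1306.1605.

\bibitem[AYZ]{AYZ} A. Avila, J. You and Q. Zhou, \emph{Dry Ten Martini Problem in the non-critical case}, arXiv:2306.16254.

\bibitem[BMW]{BMW} D. Bath, M. Musta\c t\u a and U. Walther, \emph{Singularities of square-free polynomials}, preprint, 2024.

\bibitem[BHJ]{BHJ} S. Becker, R. Han and S. Jitomirskaya, \emph{Cantor spectrum of graphene in magnetic fields}, Invent. Math. 218 (2019), 979--1041.

\bibitem[BS]{BS} J. Bellissard and B. Simon, \emph{Cantor spectrum for the almost Mathieu equation}, J. Funct. Anal. 48 (1982), 408--419.

\bibitem[BG]{BG} E. Bombieri and W. Gubler, \emph{Heights in Diophantine Geometry}, Cambridge University Press, 2006.

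\bibitem[BF]{BF} D. S. Borgnia and M. Faust, \emph{The Dry Ten Martini Problem at Criticality}, arXiv:2112.06869.

\bibitem[CEY]{CEY} M.-D. Choi, G. A. Elliott and N. Yui, \emph{Gauss polynomials and the rotation algebra}, Invent. Math. 99 (1990), 225--246.

\bibitem[DV]{DV} L. Di Vizio, \emph{Arithmetic theory of $q$-difference equations}, Invent. Math. 150 (2002), 517--578.

\bibitem[DS]{DS} R. J. Duffin and A. C. Schaeffer, \emph{Khintchine's problem in metric Diophantine approximation}, Duke Math. J. 8 (1941), 243--255.

\bibitem[Fa]{Fa} M. Farber, \emph{Geometry of growth: approximation theorems for $L^2$ invariants}, Math. Ann. 311 (1998), 335--375.

\bibitem[FS]{FS} M. Faust and F. Sottile, \emph{Critical points of discrete periodic operators}, arXiv:2206.13649.

\bibitem[GJY1]{GJY1} L. Ge, S. Jitomirskaya and J. You, \emph{The Robust Ten Martini Problem}, arXiv:2609.15812.

\bibitem[GJY2]{GJY2} L. Ge, S. Jitomirskaya and J. You, \emph{The Supercritical Ten Martini Problem}, arXiv:2611.13068.

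\bibitem[GKZ]{GKZ} I. M. Gelfand, M. M. Kapranov and A. V. Zelevinsky, \emph{Discriminants, Resultants, and Multidimensional Determinants}, Birkh\"auser, 1994.

\bibitem[GS]{GS} M. Goldstein and W. Schlag, \emph{On resonances and the formation of gaps in the spectrum of quasi-periodic Schr\"odinger equations}, Ann. of Math. 173 (2011), 337--475.

\bibitem[GSY]{GSY} M. Gomez Solis, D. Spedale and F. Yang, \emph{On the spectrum of magnetic Laplacian on the Lieb lattice}, arXiv:2401.11405.

\bibitem[HL]{HL} D. J. Hartfiel and R. Loewy, \emph{On matrices having equal corresponding principal minors}, Linear Algebra Appl. 58 (1984), 147--167.

\bibitem[Lu]{Lu} W. L\"uck, \emph{Approximating $L^2$-invariants by their finite-dimensional analogues}, Geom. Funct. Anal. 4 (1994), 455--481.

\bibitem[MSY]{MSY} V. Mathai, T. Schick and S. Yates, \emph{Approximating spectral invariants of Harper operators on graphs II}, Proc. Amer. Math. Soc. 131 (2003), 1917--1923.

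\bibitem[MY]{MY} V. Mathai and S. Yates, \emph{Approximating spectral invariants of Harper operators on graphs}, J. Funct. Anal. 188 (2002), 111--136.

\bibitem[Sun]{Sun} T. Sunada, \emph{A discrete analogue of periodic magnetic Schr\"odinger operators}, Contemp. Math. 173 (1994), 283--299.

\end{thebibliography}

\end{document}
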